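\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\RR}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dif}{\mathop{}\!\mathrm d}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
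\newtheorem{remark}{Remark}[section]

\begin{document}

\noindent{\LARGE\bf Existence of solutions of the semiclassical Einstein equation with prescribed classical limit\par}

\bigskip
\noindent{\small Claude. Autonomous unpublished manuscript}

\bigskip
{\small\noindent{\bf Abstract.}
We prove that classical solutions of the Einstein--Klein--Gordon system are limits, for $\hbar\to0$, of exact solutions of the semiclassical Einstein equation. The classical spacetime is four-dimensional and globally hyperbolic, with non-compact Cauchy surfaces. No symmetry, smallness or analyticity is assumed. The semiclassical solutions exist on any prescribed compact region, consist of a smooth metric and a Hadamard state, and depend smoothly on $\hbar$ down to $\hbar=0$, so they are free of runaways. The renormalization constants are arbitrary. The same holds for the mass and the curvature coupling, provided that the field is not conformally invariant and that the effective Newton constant is positive. We also prove that a smooth family which solves the equation up to $O(\hbar^N)$, with $N\le\infty$, lies within $O(\hbar^N)$ of a family of exact solutions. This justifies the expansion in $\hbar$ and the reduction of order prescription. The main step is to show that, on a compact region of any duration, every smooth conserved symmetric tensor is the stress-energy tensor of a smooth bisolution of the Klein--Gordon equation. The remainder of the perturbative series can then be absorbed in the state. As an application we obtain exact four-dimensional black hole solutions whose mass decreases at the Hawking rate.\par}

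\section{Introduction}

The influence of quantum matter on a classical spacetime is described by the semiclassical Einstein equation
\begin{equation}\label{SCE}
 G_{ab}+\Lambda g_{ab}=8\pi G\,\langle\wick{T_{ab}}\rangle_\omega .
\end{equation}
Its unknowns are the metric $g$ and the state $\omega$ of the matter. Here the matter is a real scalar field which obeys
\begin{equation}\label{KG}
 P\phi\doteq(-\square+m^2+\xi R)\phi=0 .
\end{equation}
The right-hand side of \eqref{SCE} contains fourth derivatives of the metric and depends on them non-locally. For this reason most existence theorems in the literature concern symmetric spacetimes. Flat cosmological models with conformal coupling were treated in \cite{Pin,PS}. For general coupling, local solutions were obtained by Gottschalk and Siemssen \cite{GS} and by Meda, Pinamonti and Siemssen \cite{MPS}, who isolated the non-local term of highest order and inverted it. Static and other special solutions are constructed in \cite{Sanders,JA}, and the linearization at Minkowski spacetime is analyzed in \cite{GMMPS}.

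A basic question is left open by these results, namely whether \eqref{SCE} reproduces general relativity when $\hbar$ is small. The highest derivatives are multiplied by $\hbar$, so the limit $\hbar\to0$ is singular. The linearized equation has runaway solutions which grow exponentially on the Planck time scale \cite{Horowitz}. A local existence theorem at fixed $\hbar$ therefore does not show that some solution stays close to a given classical spacetime for a time independent of $\hbar$. In applications one avoids the difficulty by expanding in $\hbar$, or by using the reduction of order prescription of Simon and Parker \cite{Simon,ParkerSimon,FW}. Both methods solve \eqref{SCE} only up to an error, and in an equation with runaways a small error need not mean that an exact solution is nearby. The relation between reduction of order and the exact equation is one of the problems raised in the conclusion of \cite{MPS}. Ju\'arez-Aubry, Kay, Miramontes and Sudarsky \cite{JKMS} call a family of exact solutions \emph{physical} if it is smooth in $\hbar$ at $\hbar=0$, and they base a conjectural initial value formulation on this notion. To our knowledge such families were known only in special cases.

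In this paper we prove that physical solutions exist near general classical solutions. Let $(\cM,g_0,\varphi_0)$ be a smooth globally hyperbolic solution of the classical Einstein--Klein--Gordon system with non-compact Cauchy surfaces. Assume that $(m,\xi)\ne(0,\frac16)$ and $8\pi G\xi\varphi_0^2<1$; both conditions are automatic for minimal coupling. Fix any renormalization constants, any Hadamard state on $(\cM,g_0)$ and any compact set $K\subset\cM$. Our results are the following.
\begin{itemize}
\item For all small $\hbar$, equation \eqref{SCE} has an exact solution $(g_\hbar,\omega_\hbar)$ on a globally hyperbolic neighbourhood of $K$. The metric is smooth and the state is Hadamard. The family is smooth in $\hbar\ge0$ and reduces to the given data at $\hbar=0$ (Theorem \ref{thm:limit}).
\item A smooth family which solves \eqref{SCE} up to $O(\hbar^N)$, where $1\le N\le\infty$, can be changed by $O(\hbar^N)$ into a family of exact solutions (Theorem \ref{thm:main}).
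\end{itemize}
The set $K$ may be, for instance, an arbitrarily large part of a flat or open cosmological model, of a gravitational collapse, or of a spacetime in which black holes merge. It may contain horizons and caustics. For the Schwarzschild spacetime and the Unruh state we obtain exact solutions in which the black hole loses mass at the Hawking rate (Corollary \ref{cor:bh}).

The proof never inverts the higher derivative part of \eqref{SCE}. In \cite{MPS} the initial energy constraint is read as a condition on the state. We take this point of view for all components of the equation and at all times, but only for the remainder which is left after \eqref{SCE} has been solved to all orders in $\hbar$. That remainder is a conserved tensor $E=O(\hbar^\infty)$. Adding a smooth bisolution $W$ of \eqref{KG} to the two-point function changes $\langle\wick{T_{ab}}\rangle_\omega$ by a tensor $T_{ab}[W]$ which is linear in $W$. We thus have to solve
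\begin{equation}\label{TW=E}
 T_{ab}[W]=E_{ab}\quad\text{on }K ,
\end{equation}
and we have to keep the state positive.

Equation \eqref{TW=E} is solved in Theorem \ref{thm:prescribe}. Since the Cauchy surfaces are not compact, every point is reached by an open set of null geodesics which come from the remote past without meeting a cut point. On the light cones which contain them we place two waves: one is supported inside the cone, while the other lies outside it in the past. Their product vanishes in the past, and suitable superpositions of such products have prescribed second derivatives near the given point. The errors are a Volterra operator and an operator which acts with a time delay, and both are removed by iteration (Proposition \ref{prop:jets}). Positivity is restored by adding particles of high frequency. The stress-energy tensors of these particles do not oscillate (Proposition \ref{prop:positive}), so that they can be cancelled in turn by means of \eqref{TW=E}.

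The solvability of \eqref{TW=E} is dual to a linearized inverse problem for the wave equation, and the argument owes to that subject. Waves with a variable delay, whose trace on the wave front controls an unknown coefficient, are used in the Bukhgeim--Klibanov type estimates of Krishnan, Rakesh and Senapati \cite{KRS1,KRS2} in Minkowski spacetime. Oksanen, Rakesh and Salo \cite{ORS} use distorted plane waves and a spanning condition for Lorentzian metrics with smooth eikonal functions; see also \cite{FO}. We do not use these results, and we assume nothing about caustics.

The paper is organized as follows. Section \ref{se:qft} fixes the setting. Section \ref{se:prescribe} solves \eqref{TW=E}, and section \ref{se:positive} constructs the positive bisolutions. In section \ref{se:solve} we integrate the semiclassical equation, first to all orders and then exactly, and we apply the result to black holes. The last section describes what remains open. Three auxiliary lemmas are proved in the appendix.

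\section{Quantum field theory on families of spacetimes}\label{se:qft}

\subsection{Deformations of a globally hyperbolic spacetime}

Throughout, $(\cM,g_0)$ is a smooth connected four-dimensional globally hyperbolic spacetime of signature $(-,+,+,+)$, \emph{with non-compact Cauchy surfaces}. By \cite{BS} we may write $\cM=\RR\times\Sigma$, where the projection $t$ on the first factor has past-directed timelike gradient and its level sets are Cauchy surfaces. We call $\cP\subset\cM$ a past set if $J^-(\cP)\subset\cP$.

A \emph{deformation} is a family of metrics $g_s$, $s\in[0,s_0]^d$, which is smooth in $(s,x)$ and equals $g_0$ for $s=0$ and outside a fixed compact subset of $\cM$. We decrease $s_0$ whenever this is convenient. In particular, $t$ has the above properties for every $g_s$. Causal sets, covariant derivatives and operators refer to $g_s$ unless they carry the index $0$. The limit curve theorem, applied to causal curves parametrized by $t$, gives the following fact and its time reverse.
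\begin{itemize}
\item[(U)] If $C$ is compact and an open set contains $J_0^-(C)\cap\{t\ge t_1\}$, then it also contains $J^-(C')\cap\{t\ge t_1\}$ for some compact neighbourhood $C'$ of $C$ and all small $s$.
\end{itemize}

A smooth family of fields is $O(|s|^N)$ on an open set if its Taylor coefficients at $s=0$ of degree less than $N$ vanish there. This is equivalent to the corresponding bound in every $C^k$ norm on compact subsets. For $N=\infty$ we call the family \emph{flat}.

A \emph{smooth operator family} consists of continuous linear maps $L_s$ between Fr\'echet spaces of smooth fields such that $s\mapsto L_sf$ is smooth for each $f$. By the Banach--Steinhaus theorem each derivative $\partial_s^\alpha L_s$ is equicontinuous. Hence such families can be composed, they map bounded sets to bounded sets uniformly in $s$, and they map smooth or flat families $f_s$ to families of the same kind. Examples are the solution map of the Cauchy problem for $P$ and the retarded and advanced fundamental solutions $\Delta_R,\Delta_A$, acting on sources with support in a fixed compact set. This follows from the standard theory \cite{BGP} by differentiating the equation in $s$. We put $\Delta\doteq\Delta_R-\Delta_A$.

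\subsection{Scalar quantum field and its stress-energy tensor}

A \emph{smooth bisolution} is a real function $W\in C^\infty(\cM\times\cM)$ which solves \eqref{KG} in each variable. If $W$ is symmetric, $W\ge0$ means that $W(f,f)\ge0$ for all real test functions $f$. We denote the restriction to the diagonal by square brackets and derivatives in the second variable by primed indices, and we set
\[
 w\doteq[W],\qquad w_a\doteq[\nabla_{a'}W],\qquad w_{ab}\doteq[\nabla_{a'}\nabla_{b'}W].
\]
The classical stress-energy tensor is
\[
 \nabla_a\phi\nabla_b\phi-\tfrac12g_{ab}(\nabla^c\phi\nabla_c\phi+m^2\phi^2)+\xi(G_{ab}-\nabla_a\nabla_b+g_{ab}\square)\phi^2 .
\]
Replacing $\phi\otimes\phi$ by the symmetric part of $W$ and using \eqref{KG}, we obtain the conserved tensor
\begin{equation}\label{TW}
 T_{ab}[W]=Q_{ab}+\xi(R_{ab}-\nabla_a\nabla_b)w+\bigl(\xi-\tfrac14\bigr)g_{ab}\square w,
 \qquad Q_{ab}\doteq[\nabla_{(a}\nabla_{b')}W]=\nabla_{(a}w_{b)}-w_{ab}.
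\end{equation}

The quantum field satisfies $[\phi(f),\phi(f')]=\ii\hbar\Delta(f,f')$. As in \cite{JKMS}, the constants $m\ge0$, $\xi$, $G$ and $\Lambda$ do not depend on $\hbar$. We use Gaussian states with one-point function $\varphi$ and two-point function
\[
 \omega_2=\varphi\otimes\varphi+\hbar\lambda .
\]
Here $\varphi$ is a smooth real solution of \eqref{KG}, and $\lambda$ is a \emph{Hadamard two-point function}, that is, a distributional bisolution of positive type, with antisymmetric part $\frac\ii2\Delta$, which has the Hadamard form \cite{KW}. The Hadamard form propagates from a neighbourhood of a Cauchy surface to the whole spacetime \cite{FSW,KW}. If $W\ge0$ is a symmetric smooth bisolution, $\lambda+W$ is again a Hadamard two-point function.

Point splitting gives
\[
 \langle\wick{T_{ab}}\rangle_\omega=T_{ab}[\varphi\otimes\varphi]+\hbar\,\Theta_{ab}[\lambda].
\]
The tensor $\Theta[\lambda]$ is obtained by subtracting the Hadamard parametrix from $\lambda$, applying a second order differential operator, restricting to the diagonal and adding local curvature terms. These terms contain the renormalization constants, which we fix arbitrarily and independently of $\hbar$. We shall use that \cite{Moretti03,HW05}
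\begin{equation}\label{Theta}
 \nabla^a\Theta_{ab}[\lambda]=0,\qquad \Theta[\lambda+W]=\Theta[\lambda]+T[W].
\end{equation}
Equation \eqref{SCE} is the vanishing of the conserved tensor
\begin{equation}\label{defect}
 \cE_\hbar(g,\varphi,\lambda)_{ab}\doteq\frac{G_{ab}+\Lambda g_{ab}}{8\pi G}-T_{ab}[\varphi\otimes\varphi]-\hbar\,\Theta_{ab}[\lambda].
\end{equation}
For $\hbar=0$ it is the classical Einstein equation.

\begin{definition}\label{def:admissible}
An \emph{admissible family} $(g_s,\varphi_s,\lambda_s)$ consists of a deformation $g_s$, of solutions $\varphi_s$ of \eqref{KG} which are smooth in $(s,x)$, and of Hadamard two-point functions $\lambda_s$ for $g_s$. We require that there is a time $t_-$, earlier than the support of the deformation, such that $\lambda_s-\lambda_0$ is smooth in $(s,x,y)$ for $t(x),t(y)<t_-$.
\end{definition}

For an admissible family $\Theta[\lambda_s]$ is smooth in $(s,x)$; this is Lemma \ref{le:smooth}. Equation \eqref{SCE} will be imposed on a bounded region only. The spacetime outside that region serves to compare states which belong to different metrics.

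\section{Bisolutions with prescribed stress-energy tensor}\label{se:prescribe}

In this section $g_s$ is any deformation of $g_0$, and no field equation is imposed on $g_0$. All statements hold for small $s$.

\subsection{Light cones with vertex in the remote past}

\begin{lemma}\label{le:cones}
Let $p\in\cM$ and $t_*<t(p)$. There is a non-empty open set of past-directed $g_0$-null directions at $p$ with the following property. Let $\gamma$ be the segment, from $p$ down to the time $t_*-1$, of the $g_0$-geodesic with one of these directions. Then there are an open neighbourhood $\cT$ of $\gamma$, an open interval $\cI$, a curve $q:\cI\to\cM$ and a function $\eta:\cT\to\cI$, smooth in $(s,x)$, such that
\begin{equation}\label{cones}
 J^+(q(\ell))\cap\cT=\{\eta\ge\ell\},\qquad I^+(q(\ell))\cap\cT=\{\eta>\ell\},\qquad \ell\in\cI .
\end{equation}
The gradient of $\eta$ is null, non-zero and past-directed, and for $s=0$ it is tangent to $\gamma$.
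\end{lemma}

\begin{proof}
Call a null $g_0$-geodesic segment \emph{regular} if its endpoints are not conjugate and are joined by no other causal geodesic. A proper subsegment of an achronal null segment is regular \cite[Propositions 10.46 and 10.48]{ONeill}. A regular segment is achronal, because chronologically related points are joined by a timelike geodesic \cite[Proposition 14.19]{ONeill}.

Consider a regular segment from $y_0$ to a later point $x_0$. For $(s,y,x)$ near $(0,y_0,x_0)$, the inverse function theorem gives a smooth solution $k=k(s,y,x)$ of $\exp_yk=x$ which is close to the initial velocity of the segment. We claim that, on a smaller neighbourhood, every causal geodesic from $y$ to $x$ has initial velocity $k$. Indeed, take causal $g_{s_n}$-geodesics from $y_n$ to $x_n$ with $(s_n,y_n,x_n)\to(0,y_0,x_0)$. A subsequence of their initial directions converges. The limiting geodesic crosses the Cauchy surface through $x_0$ transversally, and by continuous dependence it does so at $x_0$. It is therefore the given segment, and the initial velocities converge. This proves the claim. It follows that null segments close to a regular one are regular, and that
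\begin{equation}\label{Gamma}
 x\in J^+(y)\iff\Gamma(s,y,x)\doteq g_s(k,k)\le0
\end{equation}
near $(0,y_0,x_0)$.

The set $J_0^-(p)\cap\{t=t_*-4\}$ is compact and not empty. Since $\Sigma$ is connected and not compact, this set has a boundary point in its time slice. That point belongs to $J_0^-(p)\setminus I_0^-(p)$, so it is joined to $p$ by an achronal null segment. The part of this segment above $t_*-3$ is regular. Hence, for all nearby directions at $p$, the null geodesic is regular, and thus achronal, down to $t_*-3$. These directions form the required open set.

Fix one of them, and let $q_0$ be the point of its geodesic at the time $t_*-2$. The segment from $q_0$ to any point of $\gamma$ is regular. A local diffeomorphism which is injective on a compact set is injective near that set, so the local functions $k$ fit together. Thus \eqref{Gamma} holds near $\{0\}\times\{q_0\}\times\gamma$. Let $q$ be a future-directed timelike curve with $q(0)=q_0$. By the Gauss lemma, $\partial_\ell\Gamma(s,q(\ell),x)=-2g_s(k,\dot q)>0$, and the gradient of $\Gamma$ in $x$ is twice the final velocity of the geodesic. For small $\cI$ and $\cT$ the implicit function theorem defines $\eta$ by $\Gamma(s,q(\eta(x)),x)=0$. Its gradient has the stated properties, and \eqref{Gamma} gives the first identity in \eqref{cones}. The second follows by taking interiors.
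\end{proof}

\subsection{Progressing waves}

Fix $\gamma,\cT,q,\eta$ as in Lemma \ref{le:cones}, and introduce the transport operator
\[
 La\doteq-2\nabla^b\eta\,\nabla_ba-(\square\eta)\,a .
\]
The geodesic $\gamma$ extends slightly beyond $p$ inside $\cT$. We can therefore choose a time $t'>t(p)$ and an open neighbourhood $\cT'\subset\{t<t'\}$ of $\gamma$ such that the future-directed integral curves of $-\nabla\eta$ which start in $\cT'$ stay in a fixed compact subset of $\cT$ until they reach the time $t'$. We denote the Heaviside function by $\theta$.

\begin{lemma}\label{le:waves}
Let $F$ be a smooth function with support in a fixed compact subset of $\cT'$. Then
\begin{equation}\label{wave}
 \Delta_R\bigl(\delta(\eta-\ell)F\bigr)=\theta(\eta-\ell)\,Z_F(\cdot,\ell)\quad\text{on }\cT',\qquad\ell\in\RR,
\end{equation}
where $F\mapsto Z_F\in C^\infty(\cT'\times\RR)$ is a smooth operator family. The function $Z_F(x,\eta(x))$ is the retarded solution $a_0$ of $La_0=F$. Moreover, $Z_F(x,\ell)=0$ if $x\notin J^+(\supp F)$ or if $\ell$ lies outside a fixed compact subset of $\cI$.
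\end{lemma}

\begin{proof}
We work in $\{t<t'\}$. Solve $La_0=F$ and $La_{n+1}=-Pa_n$ by integration along $-\nabla\eta$, with all $a_n$ supported in the forward flow-out of $\supp F$. By Borel's lemma there is a function $a(x,z)$, smooth also in $s$ and with the same support in $x$, whose Taylor series at $z=0$ is $\sum_na_nz^n/n!$. Since $\nabla\eta$ is null,
\[
 P\bigl(\theta(\eta-\ell)\,a(\cdot,\eta-\ell)\bigr)=\delta(\eta-\ell)F+\theta(\eta-\ell)\,r(\cdot,\eta-\ell),\qquad r\doteq Pa+L\partial_za .
\]
The function $r$ vanishes to infinite order at $z=0$, so the last term is smooth in $(s,x,\ell)$. For $\ell\in\cI$ it is supported in $J^+(q(\ell))$ by \eqref{cones}. Its image under $\Delta_R$ has the same two properties, and by \eqref{cones} it vanishes on $\cT\cap\{\eta<\ell\}$. For $\ell\notin\eta(\supp F)$ the left-hand side of \eqref{wave} is zero. This proves \eqref{wave} with a function $Z_F$ which is smooth on $\{\ell\le\eta(x)\}$, jointly with $s$, and has the stated boundary value and support.

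On that set $Z_F$ is determined by \eqref{wave}. It is thus linear in $F$, and it is continuous in $F$ by the closed graph theorem. Seeley's operator \cite{Seeley} extends smooth functions from a half-line to the line, linearly and continuously. We apply it in the variable $z=\eta(x)-\ell$ at fixed $(s,x)$. We then multiply by a function in $C_0^\infty(\cI)$ which equals $1$ on the sets $\eta(\supp F)$.
\end{proof}

\subsection{Prescribing the second derivatives on the diagonal}

For a smooth bisolution $W$, let $\cA[W]$ be the trace-free part of $w_{ab}$. The next proposition says that its nine components are free. We identify the bundles of trace-free symmetric tensors for different $s$ by the trace-free projection.

\begin{proposition}\label{prop:jets}
Let $C\subset\{t>t_*\}$ be compact. There is a smooth operator family $A\mapsto W$, from smooth trace-free symmetric tensors on $\cM$ to smooth bisolutions, such that $\cA[W]=A$ on $C$. If $A$ vanishes for $t<t_1$, then $w$, $w_a$ and $w_{ab}$ vanish for $t_*<t<t_1$.
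\end{proposition}

\begin{proof}
\emph{Step 1: choices near a point.} Let $t(p)>t_*$. A quadratic form which vanishes on an open part of the null cone vanishes on the whole cone, and is then a multiple of the metric. Hence Lemma \ref{le:cones} provides nine directions for which the tensors $\dif\eta_i\otimes\dif\eta_i$ form a basis of the trace-free symmetric tensors at $p$.

For each $i$ choose $F_i\ge0$ in $C_0^\infty(\cT_i'\cap\{t<t_*\})$ which is positive at some point of $\gamma_i$. The retarded solution $\kappa_i$ of $L_i\kappa_i=F_i$ is positive at $p$. On an open neighbourhood $U'\subset\{t>t_*\}\cap\bigcap_i\cT_i'$ of $p$, the tensors
\begin{equation}\label{frame}
 \kappa_i\,\dif\eta_i\otimes\dif\eta_i,\qquad i=1,\dots,9,
\end{equation}
are therefore a frame. By (U) there are a relatively compact open neighbourhood $U_p$ of $p$ and times $t_p'>t_p>\sup_{U_p}t$ such that $J^+(\overline{U_p})\cap\{t\le t_p'\}$ lies in a fixed compact subset $C_p$ of $U'$.

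\emph{Step 2: a product of two waves.} Fix $i$ and drop it from the notation. The first wave is the solution
\[
 v_\ell\doteq\Delta\bigl(\theta(\eta-\ell)F\bigr).
\]
For $t>t_*$ we may replace $\Delta$ by $\Delta_R$. Integrating \eqref{wave} in $\ell$, we find on $U'$
\begin{equation}\label{v}
 v_\ell=\theta(\eta-\ell)\,Y(\cdot,\ell),\qquad Y(y,\ell)\doteq\int_\ell^{\eta(y)}Z_F(y,\ell')\dif\ell' .
\end{equation}
At $\ell=\eta(y)$ we have $Y=0$ and $\dif_yY=\kappa\dif\eta$.

The second wave depends on a smooth real function $f$ supported in $\overline{U_p}$. Put $\hat u_\ell\doteq Z_{Lf}(\cdot,\ell)$ on $U'\cap\{t<t_p'\}$, and extend it by zero to $\{t<t_p'\}$. By Lemma \ref{le:waves} this function is smooth and supported in $J^+(\supp f)$, and it satisfies
\[
 \hat u_{\eta(x)}(x)=f(x),\qquad \supp P\hat u_\ell\subset C_p\cap\{\eta\le\ell\}.
\]
Let $\vartheta(t)$ be smooth, equal to $1$ for $t\le t_p$ and equal to $0$ near $[t_p',\infty)$. Define
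\[
 u_\ell\doteq\Delta(\vartheta P\hat u_\ell).
\]
This is a solution on all of $\cM$. It is smooth in $(s,x,\ell)$ and vanishes for $\ell$ outside a compact subset of $\cI$. Its retarded part equals $\hat u_\ell$ for $t<t_p$. Its advanced part vanishes on $I^+(q(\ell))$, because by \eqref{cones} the source vanishes there. By continuity it vanishes on $J^+(q(\ell))$. Hence
\begin{equation}\label{u}
 u_\ell=\hat u_\ell\quad\text{on }J^+(q(\ell))\cap\{t<t_p\},\qquad\ell\in\cI .
\end{equation}
Now set $W_f(x,y)\doteq\int u_\ell(x)v_\ell(y)\dif\ell$, that is,
\begin{equation}\label{Wf}
 W_f(x,\cdot)=\Delta\Bigl(F\int_{-\infty}^{\eta(\cdot)}u_\ell(x)\dif\ell\Bigr).
\end{equation}
This formula shows that $W_f$ is a smooth bisolution and that $f\mapsto W_f$ is a smooth operator family.

We compute its derivatives at a point $(x,x)$ with $t_*<t(x)<t_p$. Suppose first that $x\notin J^+(\supp f)$. If $x'\in\supp F\cap J^-(x)$ and if $\ell\in\cI$ satisfies $\ell\le\eta(x')$, then $x\in J^+(q(\ell))$ by \eqref{cones}. So $u_\ell(x)=0$ by \eqref{u}. The source in \eqref{Wf} thus vanishes on $J^-(x)$, and $W_f(x,\cdot)$ vanishes on $I^-(x)\cap\{t>t_*\}$. By smoothness,
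\begin{equation}\label{causal}
 w=w_a=w_{ab}=0\quad\text{on }\{t_*<t<t_p\}\setminus J^+(\supp f).
\end{equation}
Suppose next that $x\in J^+(\supp f)$, so that $x\in C_p$. For $y$ near $x$, \eqref{v} gives
\[
 W_f(x,y)=\int_{-\infty}^{\eta(y)}u_\ell(x)\,Y(y,\ell)\dif\ell .
\]
We differentiate twice in $y$ and put $y=x$. Only values $\ell\le\eta(x)$ occur, so \eqref{u} applies, and
\[
 w_{ab}(x)=f\kappa\,\nabla_a\eta\nabla_b\eta+\int_{-\infty}^{\eta(x)}\hat u_\ell(x)\,\nabla_a\nabla_bY(x,\ell)\dif\ell .
\]
Let $c(x,\ell)$ be the trace-free part of $\nabla\nabla Y$, multiplied by a fixed function in $C_0^\infty(U'\times\RR)$ which equals $1$ for all the pairs $(x,\ell)$ that contribute here. Write $c(x,\ell)=\int\hat c(x,\nu)\ee^{\ii\nu\ell}\dif\nu$. Using \eqref{wave} and \eqref{causal}, we obtain
\begin{equation}\label{local}
 \cA[W_f]=f\kappa\,\dif\eta\otimes\dif\eta+\cV f\quad\text{for }t_*<t<t_p,\qquad
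 \cV f\doteq\int\hat c(\cdot,\nu)\,\Delta_R\bigl(\ee^{\ii\nu\eta}Lf\bigr)\dif\nu .
\end{equation}
The last formula defines $\cV f$ on all of $\cM$, with support in $J^+(\supp f)$.

\emph{Step 3: $\cV$ is a Volterra operator.} With an auxiliary Riemannian metric and its connection $D$, define
\[
 \|f\|_{k,\alpha}^2\doteq\sum_{n\le k}\int_\cM\ee^{-2\alpha t}|D^nf|^2,\qquad\alpha>0 .
\]
Let $k\ge1$, let $\zeta$ be a compactly supported cutoff, and let $h$ have support in a fixed compact set. The energy inequality bounds the $L^2$ norms, on a time slice, of the derivatives of $\Delta_Rh$ up to order $k$ by the time integral of the corresponding norms of $h$ up to order $k-1$. Young's inequality in $t$ then gives
\[
 \|\zeta\Delta_Rh\|_{k,\alpha}\le C_k\,\alpha^{-1}\|h\|_{k-1,\alpha}.
\]
The operator $L$ has order one, and $\hat c$ decreases rapidly in $\nu$ together with all its derivatives. Therefore
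\begin{equation}\label{volterra}
 \|\cV f\|_{k,\alpha}\le C_k'\,\alpha^{-1}\|f\|_{k,\alpha},
\end{equation}
with constants independent of $\alpha$ and $s$.

\emph{Step 4: gluing.} Choose $\zeta\in C_0^\infty(\{t>t_*\})$ equal to $1$ on $C$. Let $\mathcal X$ be the space of smooth trace-free symmetric tensors supported in $\supp\zeta$. Cover $\supp\zeta$ by finitely many sets $U_p$, take a subordinate partition of unity $\rho_p$, and let
\[
 \delta\doteq\min_p\bigl(t_p-\sup\nolimits_{U_p}t\bigr)>0 .
\]
For $A'\in\mathcal X$, let $f_{p,i}$ be the components of $\rho_pA'$ in the frame \eqref{frame}. Let $\mathcal WA'$ be the sum of the bisolutions $W_{f_{p,i}}$, and let $\cV A'$ now denote the sum of the corresponding terms in \eqref{local}. Define $\cD$ by
\[
 \cA[\mathcal WA']=A'+\cV A'+\cD A' .
\]
These are smooth operator families. Suppose that $A'$ vanishes for $t<t_1$. For each $p$, either $\rho_pA'=0$ or $t_p\ge t_1+\delta$. By \eqref{local}, $\zeta\cD A'$ then vanishes for $t<t_1+\delta$.

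For each $k$ we may take $\alpha$ large in \eqref{volterra}. Thus the Neumann series for $(1+\zeta\cV)^{-1}$ converges in the operator norm of every $H^k$, uniformly in $s$. The inverses are equicontinuous on $\mathcal X$, and the resolvent identity shows that they form a smooth operator family. They preserve the property of vanishing for $t<t_1$. Since $t$ is bounded on $\supp\zeta$, it follows that $(1+\zeta\cV)^{-1}\zeta\cD$ is nilpotent. The sum
\[
 A'\doteq\sum_{n\ge0}\bigl(-(1+\zeta\cV)^{-1}\zeta\cD\bigr)^n(1+\zeta\cV)^{-1}\zeta A
\]
is therefore finite, and it solves $A'+\zeta(\cV+\cD)A'=\zeta A$. The bisolution $W\doteq\mathcal WA'$ satisfies $\cA[W]=A$ on $C$. If $A$ vanishes for $t<t_1$, so does $A'$. In that case only terms with $t_p>t_1$ contribute to $W$, and \eqref{causal} gives the last statement.
\end{proof}

\begin{remark}
The waves $u_\ell$ and $v_\ell$ may form caustics and meet again after the time $t_p$. These effects are contained in $\cD$, which may lose derivatives. The loss is harmless because $\cD$ is applied finitely many times.
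\end{remark}

\subsection{Prescribing the stress-energy tensor}

\begin{theorem}\label{thm:prescribe}
Let $(m,\xi)\ne(0,\frac16)$. Let $K\subset\{t>t_1\}$ be compact, and let $\cN$ be an open neighbourhood of $J_0^-(K)\cap\{t\ge t_1\}$. For small $s$ there is a smooth operator family $\cR_s$, from smooth symmetric tensors on $\cN$ to symmetric smooth bisolutions, such that
\[
 \nabla^aE_{ab}=0\ \text{ on }\cN\quad\Longrightarrow\quad T[\cR_sE]=E\ \text{ on }K .
\]
\end{theorem}

\begin{proof}
Put $V\doteq m^2+\xi R$. Every smooth bisolution satisfies
\begin{equation}\label{system}
 g^{ab}w_{ab}=Vw,\qquad \square w=2\nabla^aw_a,\qquad
 \square w_b+R_b{}^aw_a+w\nabla_bV=2\nabla^aw_{ab}.
\end{equation}
For $W=u\otimes v$ this follows from the Leibniz rule and from $\square\nabla_bv=\nabla_b(Vv)+R_b{}^a\nabla_av$. The computation for general $W$ is the same. If we substitute $w_{ab}=A_{ab}+\frac14g_{ab}Vw$, the last two equations become a normally hyperbolic system for $(w,w_a)$ with source $(0,2\nabla^aA_{ab})$. We shall find a solution of \eqref{system} whose stress-energy tensor is $E$, and then realize its trace-free part $A$ by a bisolution.

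By (U), $K$ has a compact neighbourhood $K'$ such that, for the open past set $\cP\doteq I^-(K')\supset K$, the set $\cP\cap\{t\ge t_1\}$ lies in a fixed compact subset of $\cN$. We multiply $E$ by a function in $C_0^\infty(\cN)$ which equals $1$ near that subset. Let $C\subset\{t\ge t_1-1\}$ be a fixed compact set which contains $\cP\cap\{t\ge t_1-1\}$. Lemma \ref{le:switch}, with $t_1<t_2<\min_Kt$, gives a tensor $E'$ which has compact support in $\{t\ge t_1\}$, is conserved on $\cP$, and equals $E$ on $K$.

Let $\hat w$ be the solution, vanishing for $t<t_1$, of
\begin{equation}\label{trace}
 \bigl(3(\xi-\tfrac16)\square-m^2\bigr)\hat w=g^{ab}E'_{ab}.
\end{equation}
This is a wave equation if $\xi\ne\frac16$, and an algebraic equation if $\xi=\frac16$ and $m\ne0$. In accordance with \eqref{TW}, define
\begin{gather*}
 \hat Q_{ab}\doteq E'_{ab}-\xi(R_{ab}-\nabla_a\nabla_b)\hat w-(\xi-\tfrac14)g_{ab}\square\hat w,\\
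 \hat w_a\doteq\tfrac12\nabla_a\hat w,\qquad \hat w_{ab}\doteq\tfrac12\nabla_a\nabla_b\hat w-\hat Q_{ab}.
\end{gather*}
Equation \eqref{trace}, the conservation of $E'$ and the contracted Bianchi identity give, on $\cP$,
\[
 g^{ab}\hat Q_{ab}=\tfrac12\square\hat w-V\hat w,\qquad
 \nabla^a\hat Q_{ab}=\tfrac14\nabla_b\square\hat w-\tfrac12\hat w\nabla_bV .
\]
These are the first and the third equation of \eqref{system} for $(\hat w,\hat w_a,\hat w_{ab})$. The second one holds by definition.

Let $A$ be the trace-free part of $\hat w_{ab}$, and let $W$ be given by Proposition \ref{prop:jets} with $t_*=t_1-2$. On $\cP\cap\{t>t_1-1\}$ the pairs $(w,w_a)$ and $(\hat w,\hat w_a)$ solve the same normally hyperbolic system, and both vanish for $t<t_1$. Since $\cP$ is a past set, they coincide there. Then $w_{ab}=\hat w_{ab}$ as well, and \eqref{TW} gives $T[W]=E'=E$ on $K$. We define $\cR_sE$ as the symmetric part of $W$. Each step of the construction is a smooth operator family.
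\end{proof}

\begin{remark}\label{re:sharp}
Neither hypothesis can be dropped from Theorem \ref{thm:prescribe}. If $(m,\xi)=(0,\frac16)$, then $T[W]$ is trace-free. For compact Cauchy surfaces, consider $\RR\times S^3$ with unit radius and $m^2+6\xi=1$. All solutions of \eqref{KG} are $2\pi$-periodic in $t$, whereas the spatial metric multiplied by any function of $t$ is a conserved tensor.
\end{remark}

\section{Positive bisolutions}\label{se:positive}

The bisolutions of Theorem \ref{thm:prescribe} have no sign. We now construct positive ones which dominate them. The essential point is that the power of $j$ in (b) below does not depend on the number of derivatives. Given a time $t_-$ and a function $\chi\in C_0^\infty(\Sigma)$, we write $W^\chi$ for the bisolution whose Cauchy data at $t_-$ are those of $W$ multiplied by $\chi\otimes\chi$.

\begin{proposition}\label{prop:positive}
Let $\cO$ be an open set with compact closure in $\{t>t_-\}$. There are a function $\chi$ and a sequence of Cauchy data at $t_-$, depending only on $g_0$, $\cO$, $t_-$ and the constants in \eqref{KG}, with the following property. For every deformation supported in $\{t>t_-\}$ and all small $s$, we have $W^\chi=W$ on $\cO\times\cO$ for every smooth bisolution $W$, and the symmetric smooth bisolutions $\Pi_j$, $j\ge1$, with these data satisfy:
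\begin{itemize}
\item[(a)] $\Pi_j\ge0$, and $\sum_jd_j\Pi_j$ converges in $C^\infty$, jointly in $(s,x,y)$, for every rapidly decreasing sequence $d_j$;
\item[(b)] the tensors $j^{-6}\,T[\Pi_j]$ are bounded in $C^\infty(\cO)$, uniformly in $j$ and $s$;
\item[(c)] if $\mathcal B$ is a set of symmetric smooth bisolutions, possibly for different values of $s$, which is bounded in $C^\infty(\cM\times\cM)$, then there is a rapidly decreasing sequence $d_j\ge0$ such that
\[
 \pm W^\chi\le\sum_jd_j\Pi_j\qquad\text{for all }W\in\mathcal B,
\]
where both sides refer to the same $s$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $\chi$ equal to $1$ near the projection to $\Sigma$ of $J_0^-(\overline\cO)\cap\{t\ge t_-\}$. The identity $W^\chi=W$ on $\cO\times\cO$ then follows from (U). Let $\Sigma_1$ be a compact neighbourhood of $\supp\chi$, and let $t_+>\sup_\cO t$.

We use the deformation argument of \cite{FNW}. Embed a neighbourhood of $\Sigma_1$ in a closed three-manifold $\hat\Sigma$. Fix a Riemannian metric on $\hat\Sigma$ with Laplacian $\vec\nabla^2$, and put $\Omega\doteq(1-\vec\nabla^2)^{1/2}$. By interpolating lapse, shift, spatial metric and potential we obtain a smooth family of Klein--Gordon operators $\hat P$ on $\RR\times\hat\Sigma$, with spacelike time slices, such that
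\[
 \hat P=P\ \text{ on }[t_-,t_+]\times\Sigma_1,\qquad \hat P=\partial_t^2+\Omega^2\ \text{ for }t\le t_--1 ,
\]
and such that for $t\le t_-$ the operator $\hat P$ depends neither on $s$ nor on the deformation.

Let $e_n$ be a real orthonormal basis of eigenfunctions of $\Omega$, with eigenvalues $\Omega_n$. Let $z_\mu$ run over the solutions of $\hat Pz=0$ which equal $\cos(\Omega_nt)e_n$ or $\sin(\Omega_nt)e_n$ at early times, and write $\Omega_\mu$ for the corresponding eigenvalue. Let $y_\mu$ be the solution on $\cM$ whose Cauchy data at $t_-$ are $\chi$ times those of $z_\mu$. By (U) we have $y_\mu=z_\mu$ on $\cO$. Fix $\rho\ge0$ in $C_0^\infty(\RR)$ with $\rho=1$ on $[0,1]$, and define
\[
 \Pi_j\doteq\sum_\mu\rho(\Omega_\mu/j)\,y_\mu\otimes y_\mu .
\]
The number of terms and each $C^k$ seminorm grow at most polynomially in $j$. This proves (a).

For (c), cut off the Cauchy data of $W\in\mathcal B$ with a function which is supported in $\Sigma_1$ and equals $1$ on $\supp\chi$, and evolve them with $\hat P$. At early times we obtain a set of data which is bounded in $C^\infty(\hat\Sigma\times\hat\Sigma)$. The resulting bisolution therefore has an expansion $\sum W_{\mu\nu}z_\mu\otimes z_\nu$ with symmetric coefficients which decrease rapidly in $\Omega_\mu$ and $\Omega_\nu$, uniformly on $\mathcal B$. Then $W^\chi=\sum W_{\mu\nu}y_\mu\otimes y_\nu$, and the inequality $2|ab|\le a^2+b^2$ gives
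\[
 \pm W^\chi\le\sum_\mu r_\mu\,y_\mu\otimes y_\mu,\qquad r_\mu\doteq\sup_{W\in\mathcal B}\sum_\nu|W_{\mu\nu}| .
\]
The sequence $d_j\doteq\sup\{r_\mu:\Omega_\mu>j-1\}$ decreases rapidly, and $r_\mu\le d_j\,\rho(\Omega_\mu/j)$ for $j=\lceil\Omega_\mu\rceil$. This proves (c).

For (b) we use the pseudodifferential operators $\Psi^k=\Psi^k_{1,0}(\hat\Sigma)$. All bounds below are uniform in $j$, $s$ and $t\in[t_--2,t_+]$. Up to a positive factor, $\hat P=\partial_t^2+p_1\partial_t+p_2$, where $p_i$ is a spatial differential operator of order $i$. There is a classical operator $b(t)\in\Psi^1$, smooth in $(s,t)$ and equal to $\Omega$ at early times, such that
\[
 \ii\partial_tb-b^2+\ii p_1b+p_2\in\Psi^{-\infty}.
\]
This is the usual factorization of a strictly hyperbolic operator, compare \cite{GW}. The principal symbol of $b$ is the larger of the two real characteristic roots. Since the roots are simple, the lower order symbols are determined recursively.

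Let $U(t)$ and $\mathcal U(t)$ be the operator solutions of $\partial_tU=\ii bU$ and $\hat P\,\mathcal U=0$ which equal $\ee^{\ii t\Omega}$ at early times. Since $b-b^*\in\Psi^0$, the operator $U$ is bounded on every Sobolev space. As $\hat PU$ is smoothing, so is $\mathcal U-U$, together with its time derivatives. On $\cO\times\cO$, the function $j^{-6}\Pi_j$ is the real part of the kernel of
\[
 \mathcal U(t)\,a_j\,\mathcal U(t')^*,\qquad a_j\doteq j^{-6}\rho(\Omega/j).
\]
Replacing $\mathcal U$ by $U$ changes this kernel by a term which is bounded in $C^\infty$.

The functions $j^{-6}\rho(\cdot/j)$ are bounded in the symbol class $S^{-6}(\RR)$. Hence the $a_j$ are bounded in $\Psi^{-6}$ \cite[Chapter XII, \S1]{Taylor}. By Egorov's theorem \cite[Chapter VIII]{Taylor}, conjugation with the evolution generated by a classical first order operator with real principal symbol preserves bounded subsets of $\Psi^k$. Since also $UU^*\in\Psi^0$, the operators $a_j(t)\doteq U(t)a_jU(t)^*$ are bounded in $\Psi^{-6}$. So are their time derivatives, because
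\[
 \partial_ta_j(t)=\ii[b,a_j(t)]+\ii a_j(t)(b-b^*).
\]
The fields $w$ and $Q_{ab}$ in \eqref{TW} involve at most one derivative in each variable, and a time derivative of $U$ produces a factor $\ii b$. These fields are thus diagonal values of kernels of operators which are bounded in $\Psi^{-4}$ together with their time derivatives. Since $\dim\hat\Sigma=3$, such symbols and all their derivatives in $(t,x)$ are integrable in the momentum, with uniform bounds. This proves (b).
\end{proof}

\section{Integration of the semiclassical Einstein equation}\label{se:solve}

From now on we make the following assumption, in addition to those of section \ref{se:qft}.
\begin{itemize}
\item[(H)] The pair $(g_0,\varphi_0)$ is a smooth solution of the classical Einstein--Klein--Gordon system on $\cM$. Moreover $8\pi G\xi\varphi_0^2<1$ and $(m,\xi)\ne(0,\frac16)$.
\end{itemize}
We fix a compact set $C$ and a time $t_0$, and we put
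\begin{equation}\label{region}
 \cP\doteq I_0^-(C),\qquad\cO\doteq\cP\cap\{t>t_0\}.
\end{equation}
The set $\cO$ is relatively compact, and every compact subset of $\cM$ lies in a set of this form. We also fix a compact set $K\subset\cO$ and an admissible family $(g_\hbar,\varphi_\hbar,\lambda_\hbar)$ with parameter $\hbar$, which starts at $(g_0,\varphi_0)$ and satisfies
\begin{equation}\label{approx}
 \cE_\hbar(g_\hbar,\varphi_\hbar,\lambda_\hbar)=O(\hbar^N)\quad\text{on }\cO,\qquad1\le N\le\infty .
\end{equation}
For $N=1$ this holds for every such family, in particular for a constant one.

\subsection{Solution to all orders}

Choose $t_-<t_0$ as in Definition \ref{def:admissible}, and let $\chi$ and $\Pi_j$ be given by Proposition \ref{prop:positive}. Let $g$ belong to a deformation supported in $\{t>t_-\}$. We denote by $\varphi_\hbar[g]$ and $\lambda_\hbar[g]$ the solution and the Hadamard two-point function for $g$ which agree with $\varphi_\hbar$ and $\lambda_\hbar$ for $t<t_-$.

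To leave room for corrections of either sign, we add to the two-point function a multiple of the positive bisolution
\[
 B\doteq\sum_j2^{-j}\Pi_j .
\]
Its coefficient $\beta$ is at first an independent parameter. For $s=(\hbar,\beta)$ we set
\[
 \cF_s(g)\doteq\cE_\hbar\bigl(g,\varphi_\hbar[g],\lambda_\hbar[g]\bigr)-\beta\,T[B].
\]
This tensor is conserved with respect to $g$. By Lemma \ref{le:smooth} it is jointly smooth in $x$, in $s$ and in the parameters of the deformation.

\begin{proposition}\label{prop:formal}
Let $t_0<t_\infty<\min_Kt$. There is a deformation $\hat g_s$, supported in $\{t>t_-\}$, such that $\cF_s(\hat g_s)$ is flat on $\cN\doteq\cP\cap\{t>t_\infty\}$ and $\hat g_{(\hbar,0)}-g_\hbar=O(\hbar^N)$.
\end{proposition}

\begin{proof}
Choose times $t_0<t_1<\dots<t_\infty$ and put $\cO_n\doteq\cP\cap\{t>t_n\}$. We construct symmetric tensors $h_\alpha$, for $\alpha\in\mathbb N_0^2\setminus\{0\}$, with supports in one compact subset of $\{t\ge t_0\}$, such that
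\begin{equation}\label{induction}
 \cF_s(g^n_s)=O(|s|^{n+1})\quad\text{on }\cO_n,\qquad g_s^n\doteq g_\hbar+\sum_{1\le|\alpha|\le n}s^\alpha h_\alpha .
\end{equation}
For $n=0$ this is the classical equation.

Assume \eqref{induction} for $n-1$, and let $E_\alpha$, $|\alpha|=n$, be the Taylor coefficients of degree $n$ of $\cF_s(g_s^{n-1})$. The coefficients of lower degree vanish on $\cO_{n-1}$, so each $E_\alpha$ is conserved there with respect to $g_0$. Lemma \ref{le:switch}, applied with $\overline\cO$ and the times $t_{n-1}<t_n$, gives a tensor $E_\alpha'$ with compact support in $\{t\ge t_{n-1}\}$ which is conserved on $\cP$ and equals $E_\alpha$ on $\cO_n$. Lemma \ref{le:linear} gives a solution $(h_\alpha,\psi_\alpha)$ on $\cP$ of the linearized classical system with source $-E_\alpha'$, which vanishes for $t<t_{n-1}$. We multiply $h_\alpha$ by a fixed compactly supported function equal to $1$ on $\overline\cO$. This does not change it on $\cP$.

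Since $\cP$ is a past set, $\psi_\alpha$ is there the derivative of $\varphi_0[g]$ at $g_0$ in the direction $h_\alpha$. The derivative of $\cF_0$ at $g_0$ in that direction is therefore $-E_\alpha$ on $\cO_n$. We apply Taylor's formula to the deformation $g_s^{n-1}+\sum_{|\alpha|=n}\mu_\alpha h_\alpha$ with parameters $(s,\mu)$, and obtain on $\cO_n$
\[
 \cF_s\Bigl(g_s^{n-1}+\sum\mu_\alpha h_\alpha\Bigr)=\cF_s(g_s^{n-1})-\sum\mu_\alpha E_\alpha+O\bigl(|s||\mu|+|\mu|^2\bigr).
\]
The choice $\mu_\alpha=s^\alpha$ yields \eqref{induction}. For $n<N$ we may take $h_{(n,0)}=0$, because then $g^{n-1}_{(\hbar,0)}=g_\hbar$ by induction, and $E_{(n,0)}$ vanishes on $\cO$ by \eqref{approx}.

By Borel's lemma there is a deformation $\hat g_s$ such that $\hat g_s-g_\hbar$ has the Taylor series $\sum s^\alpha h_\alpha$ and is supported in $\{t\ge t_0\}$. For each $n$ we can write $\hat g_s=g_s^n+\sum_{|\alpha|=n+1}s^\alpha r_\alpha(s)$ with smooth $r_\alpha$. Treating the $s^\alpha$ again as independent parameters, we get $\cF_s(\hat g_s)-\cF_s(g_s^n)=O(|s|^{n+1})$. Together with \eqref{induction} this proves flatness.
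\end{proof}

\subsection{Existence of exact solutions}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Assume {\rm(H)}. Let $\cO$ be as in \eqref{region}, let $K\subset\cO$ be compact, and let $(g_\hbar,\varphi_\hbar,\lambda_\hbar)$ be an admissible family which satisfies \eqref{approx} with $1\le N\le\infty$. Then there are $\hbar_0>0$ and an admissible family $(\tilde g_\hbar,\tilde\varphi_\hbar,\tilde\lambda_\hbar)$, $0\le\hbar\le\hbar_0$, such that
\[
 \cE_\hbar(\tilde g_\hbar,\tilde\varphi_\hbar,\tilde\lambda_\hbar)=0\ \text{ on }K,\qquad
 \tilde g_\hbar-g_\hbar=O(\hbar^N),\qquad\tilde\varphi_\hbar-\varphi_\hbar=O(\hbar^N).
\]
At early times, where both metrics equal $g_0$, we have $\tilde\varphi_\hbar=\varphi_\hbar$, and $\tilde\lambda_\hbar-\lambda_\hbar$ is a positive smooth bisolution which is $O(\hbar^\infty)$.
\end{theorem}

\begin{proof}
We work with the deformation $\hat g_s$ of Proposition \ref{prop:formal}. Theorem \ref{thm:prescribe} applies to $K$ and $\cN$, with any initial time between $t_\infty$ and $\min_Kt$. Put $\cR_s^\chi E\doteq(\cR_sE)^\chi$. This is a smooth operator family, and by Proposition \ref{prop:positive} it still satisfies $T[\cR_s^\chi E]=E$ on $K$ for conserved $E$. The family
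\[
 W_s\doteq\cR_s^\chi\,\cF_s(\hat g_s)
\]
is flat on $\cM\times\cM$.

\emph{Choice of $\beta$.} Let $\|\cdot\|_k$ be increasing seminorms which define the topology of $C^\infty(\cM\times\cM)$, and let
\[
 p_k(\hbar)\doteq\sup_{0\le\beta\le\hbar}\|W_{(\hbar,\beta)}\|_k .
\]
Choose a strictly decreasing sequence $\delta_n\to0$, with $\delta_1\le\frac12$, such that $p_n(\hbar)\le\hbar^{2n}$ for $\hbar\le\delta_n$. Take a smooth function $\vartheta\ge0$ which is $0$ on $[0,\frac12]$ and $1$ on $[1,\infty)$, and define
\[
 \beta(\hbar)\doteq\sum_{n\ge1}\hbar^n\,\vartheta(\hbar/\delta_{n+1}).
\]
Each term vanishes near $0$, and its $k$-th derivative is bounded by $C_kn^k\hbar^{n-k}$. Hence $\beta$ is smooth and flat, and $0<\beta(\hbar)\le\hbar$ for small $\hbar>0$. On $[\delta_{n+1},\delta_n]$ we have $\beta\ge\hbar^n$, so $p_k\le\beta^2$ on $(0,\delta_k]$. From now on $s=(\hbar,\beta(\hbar))$. The bisolutions $\beta^{-2}W_s$, for $\hbar>0$ in a fixed small interval, then form a bounded subset of $C^\infty(\cM\times\cM)$.

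\emph{The correction of the state.} By Proposition \ref{prop:positive}(b), the bisolutions $j^{-6}\cR_s^\chi T[\Pi_j]$ also form a bounded set. Both sets arise by applying $W\mapsto W^\chi$ to bounded sets, provided that in the definition of $p_k$ we add the seminorm of $\cR_s\cF_s(\hat g_s)$, which is flat as well. We do so. Proposition \ref{prop:positive}(c) now gives one rapidly decreasing sequence $d_j\ge0$, independent of $\hbar$, such that
\begin{equation}\label{dominate}
 \pm W_s\le\beta^2D,\qquad\pm\cR_s^\chi T[\Pi_j]\le j^6D,\qquad D\doteq\sum_jd_j\Pi_j .
\end{equation}
Choose $J$ with $\sum_{j>J}j^6d_j\le\frac12$, and let $D_J\doteq\sum_{j>J}d_j\Pi_j$. Define
\begin{equation}\label{X}
 X_\hbar\doteq\beta B+W_s+2\beta^2\bigl(D_J-\cR_s^\chi T[D_J]\bigr).
\end{equation}
This is a smooth and flat family of symmetric bisolutions. The tensor $T[D_J]$ is conserved, so the last term of \eqref{X} has no stress-energy on $K$. Thus
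\begin{equation}\label{TX}
 T[X_\hbar]=\beta\,T[B]+\cF_s(\hat g_s)=\cE_\hbar\bigl(\hat g_s,\varphi_\hbar[\hat g_s],\lambda_\hbar[\hat g_s]\bigr)\quad\text{on }K .
\end{equation}
By \eqref{dominate} and the choice of $J$ we have $\cR_s^\chi T[D_J]\le\frac12D$. Therefore
\[
 X_\hbar\ge\beta B-2\beta^2(D-D_J)\ge\beta\sum_{j\le J}\bigl(2^{-j}-2\beta d_j\bigr)\Pi_j .
\]
The sum is finite and $\beta\to0$, so $X_\hbar\ge0$ for small $\hbar$.

Finally we set
\[
 \tilde g_\hbar\doteq\hat g_s,\qquad\tilde\varphi_\hbar\doteq\varphi_\hbar[\hat g_s],\qquad
 \tilde\lambda_\hbar\doteq\lambda_\hbar[\hat g_s]+\hbar^{-1}X_\hbar .
\]
The term $\hbar^{-1}X_\hbar$ is positive, smooth and flat, so this is an admissible family. It solves the semiclassical equation on $K$ by \eqref{Theta} and \eqref{TX}. Since $\beta$ is flat, Proposition \ref{prop:formal} gives $\tilde g_\hbar-g_\hbar=O(\hbar^N)$. The difference $\tilde\varphi_\hbar-\varphi_\hbar$ is the retarded solution of a Klein--Gordon equation with source $O(\hbar^N)$, so it is $O(\hbar^N)$ too.
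\end{proof}

\begin{theorem}\label{thm:limit}
Let $(\cM,g_0)$ be globally hyperbolic with non-compact Cauchy surfaces, and assume {\rm(H)}. Fix any renormalization constants, any Hadamard two-point function $\lambda_0$ for $g_0$ and any compact set $K\subset\cM$. There is an admissible family $(g_\hbar,\varphi_\hbar,\lambda_\hbar)$, $0\le\hbar\le\hbar_0$, which starts at $(g_0,\varphi_0,\lambda_0)$, such that for $0<\hbar\le\hbar_0$ the metric $g_\hbar$ and the Hadamard state with two-point function $\varphi_\hbar\otimes\varphi_\hbar+\hbar\lambda_\hbar$ solve \eqref{SCE} on a globally hyperbolic open neighbourhood of $K$.

If a compact group of isometries of $g_0$ preserves $t$, $\varphi_0$ and $\lambda_0$, then the family can be chosen invariant.
\end{theorem}

\begin{proof}
Let $K'$ be a compact neighbourhood of $K$, and let $K''$ be a compact neighbourhood of $J_0^-(K')\cap\{t\ge\min_{K'}t\}$. Apply Theorem \ref{thm:main} to $K''$ and to the constant family, with $N=1$. The open set $I^+(K')\cap I^-(K')$, formed with $g_\hbar$, contains $K$. It is causally convex and hence globally hyperbolic. By (U) it lies in $K''$ for small $\hbar$.

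In the invariant case choose $K''$ and $\cO$ invariant, and replace $B$ in the definition of $\cF_s$ by its average $\bar B$ over the group. Then $\cF_s$ is equivariant, and we may average each $h_\alpha$. The deformation $\hat g_s$ becomes invariant. Define $X_\hbar\ge0$ by \eqref{X}, with the original $B$. Its average is positive, and on $K''$ it has the stress-energy tensor $\beta T[\bar B]+\cF_s(\hat g_s)$. This is the identity required in \eqref{TX}.
\end{proof}

\begin{remark}
Reduction of order changes \eqref{SCE} by terms which are $O(\hbar^2)$ along its solutions \cite{ParkerSimon,FW}. An admissible family which solves the reduced equation on $\cO$ thus satisfies \eqref{approx} with $N=2$. By Theorem \ref{thm:main} it is within $O(\hbar^2)$, in every $C^k$ norm, of a family of exact solutions on $K$. The case $N=\infty$ says that a perturbative solution to all orders, given by an admissible family, is the Taylor series of exact solutions. The series need not converge.
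\end{remark}

\subsection{Evaporating black holes}

Let $m=\xi=\Lambda=0$ and $\varphi_0=0$. Consider the Schwarzschild metric of mass $M$,
\[
 g_0=-\Bigl(1-\frac{2GM}r\Bigr)\dif v^2+2\dif v\dif r+r^2g_{S^2},\qquad v\in\RR,\quad r>0 .
\]
This spacetime is globally hyperbolic, with Cauchy surfaces $\RR\times S^2$, and $t$ can be chosen spherically symmetric. Dappiaggi, Moretti and Pinamonti \cite{DMP} constructed the Unruh state on it and proved that it is Hadamard. Its two-point function $\lambda_0$ is invariant under rotations and under translations of $v$. By conservation,
\[
 \mathsf L\doteq-4\pi r^2\,\Theta[\lambda_0](\partial_v,\nabla r)
\]
is then a constant. The number $\hbar\mathsf L$ is the Hawking luminosity \cite{Hawking,Candelas}. The resulting loss of mass has been studied in quasi-stationary treatments, see \cite{Bardeen,dRM}, and as a property of a given solution of \eqref{SCE}, see \cite{MPRZ}. We obtain exact solutions which exhibit it.

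\begin{corollary}\label{cor:bh}
Let $v_1<v_2$ and $0<r_1<2GM<r_2$. For all small $\hbar>0$ there is a spherically symmetric exact solution of \eqref{SCE}, with smooth metric and Hadamard state, on a region which contains $[v_1,v_2]\times[r_1,r_2]\times S^2$, where $r$ is the area radius. Its Misner--Sharp mass $\mathsf m$ and the radius $r_H(v)$ of its apparent horizon satisfy, uniformly on this set,
\[
 \mathsf m=M+O(\hbar),\qquad\partial_v\mathsf m=-\hbar\mathsf L+O(\hbar^2),\qquad
 \frac{\dif r_H}{\dif v}=-2G\hbar\mathsf L+O(\hbar^2).
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:limit} with the rotation group on a slightly larger compact set. The field $\varphi_\hbar$ vanishes, because it vanishes at early times. The area radius of $g_\hbar$ differs from that of $g_0$ by $O(\hbar)$, so we can use it as the coordinate $r$. The mass is $\mathsf m=\frac r{2G}(1-\nabla^ar\nabla_ar)$, and it is smooth in $(\hbar,v,r)$. In spherical symmetry the Einstein equation implies \cite{Hayward}
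\[
 \partial_v\mathsf m=4\pi r^2\,\langle\wick{T}\rangle_\omega(\partial_v,\nabla r).
\]
Since $\langle\wick{T_{ab}}\rangle_\omega=\hbar\,\Theta_{ab}[\lambda_0]+O(\hbar^2)$, this gives the second formula. The apparent horizon is the set $r=2G\mathsf m(v,r)$. As $\partial_r\mathsf m=O(\hbar)$, the implicit function theorem gives the third.
\end{proof}

\section{Conclusion}

Under the assumption (H), every compact part of a classical spacetime with non-compact Cauchy surfaces is a smooth limit of exact semiclassical solutions, and the expansion in $\hbar$ is asymptotic to such solutions. The runaway solutions of \eqref{SCE} do not obstruct this, because a change of the state which is smaller than every power of $\hbar$ suffices to avoid them.

These are existence results, and they give neither uniqueness nor stability. The correction of the state depends on the whole region $K$, and other states with the same expansion may well excite runaways. In particular we do not prove the conjectures of \cite{JKMS} on the initial value problem. The states we construct are in general mixed. The conformally invariant field and regions which contain a whole compact Cauchy surface are not covered, and by Remark \ref{re:sharp} they need a different argument.

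Finally, $\hbar_0$ depends on $K$ in a way which we do not control. In Corollary \ref{cor:bh} the time interval is arbitrary but fixed, so the total loss of mass is of order $\hbar$. To follow a black hole until it has lost a finite fraction of its mass one would need exact solutions for times of order $\hbar^{-1}$, and this remains open.

\appendix

\section{Auxiliary lemmas}

The first lemma is the propagation argument of \cite{FSW} with parameters. Smooth dependence on the metric is also discussed in \cite{HW01}.

\begin{lemma}\label{le:smooth}
For an admissible family, $\Theta[\lambda_s]$ is smooth in $(s,x)$.
\end{lemma}

\begin{proof}
Let $C$ be any compact set whose interior contains the support of the deformation. Then $I_0^-(C)$ is a past set for every $g_s$. We work in its relatively compact part $\mathcal Q\doteq I_0^-(C)\cap\{t>t_--1\}$.

Let $H_s^n$ be the Hadamard parametrix, truncated after the term with $\sigma^n\log\sigma$, where $\sigma$ is the world function. The function $\sigma$ and the Hadamard coefficients are obtained from ordinary differential equations along geodesics. They are therefore smooth in $(s,x,y)$ on a fixed neighbourhood of the diagonal, and they are symmetric \cite{Moretti00}. The transport equations show that $P_xH_s^n$ and $P_yH_s^n$ are sums of a smooth function and a smooth multiple of $\sigma^n\log\sigma$. Hence they are jointly of class $C^{n-1}$.

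Let $\zeta(x,y)$ be a cutoff supported in that neighbourhood and equal to $1$ near the diagonal. Choose $0<\delta<1$ so small that $\zeta=1$ near all pairs in $\overline{\mathcal Q}$ which satisfy $|t(x)-t(y)|\le\delta$ and are causally related for some $g_s$. Put $D_s\doteq\lambda_s-\zeta H_s^n$. If $x$ and $y$ range over the part of $\mathcal Q$ in a time slab of thickness $\delta$, then $P_xD_s$ and $P_yD_s$ are jointly $C^{n-1}$.

On the earliest slab $D_s$ is jointly $C^{n-1}$, by the Hadamard condition and Definition \ref{def:admissible}. We pass from one slab to an overlapping later one by solving the wave equation first in $x$ and then in $y$, with the remaining variables as parameters. By the energy estimates each step loses a number of derivatives which does not depend on $n$. The number of steps does not depend on $n$ either. So $D_s$ is jointly $C^{n-c}$ near the diagonal of $\mathcal Q$, with $c$ fixed. Up to local curvature terms, $\Theta[\lambda_s]$ is computed from the derivatives of $D_s$ of order at most two on the diagonal. Since $n$ and $C$ are arbitrary, the lemma follows.
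\end{proof}

The second lemma switches a conserved tensor on, by letting energy and momentum flow in from outside a compact set. Solving divergence equations along curves is a known method, see \cite{IMOT}. The tensor used below is that of a spinning dust \cite{Papapetrou}, here with spacelike flow lines.

\begin{lemma}\label{le:switch}
Let $g_s$ be a deformation, let $C$ be compact and let $t_1<t_2$. Let $\vartheta(t)$ be smooth, equal to $0$ for $t\le t_1$ and to $1$ for $t\ge t_2$. There is a smooth operator family $E\mapsto E'$ on smooth symmetric tensors such that $E'$ is supported in a fixed compact subset of $\{t\ge t_1\}$ and
\[
 \nabla^aE'_{ab}=\vartheta\,\nabla^aE_{ab}\ \text{ on }C,\qquad E'=E\ \text{ on }C\cap\{t\ge t_2\}.
\]
\end{lemma}

\begin{proof}
Take $\zeta\in C_0^\infty(\cM)$ equal to $1$ near $C$, and put $f^b\doteq\zeta E^{ab}\nabla_a\vartheta$. It suffices to construct a symmetric tensor $Y$, with compact support in $\{t_1\le t\le t_2\}$, such that $\nabla_aY^{ab}=f^b$ on $C$. Then $E'\doteq\zeta\vartheta E-Y$ has the stated properties.

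Since $\Sigma$ is connected and not compact, each of its points lies in an embedded cylinder $\mathbb D^2\times(0,3)$, at a height less than $1$, whose part above the height $2$ does not meet the projection of $C$. Here $\mathbb D^2$ is an open disc. By a partition of unity we may assume that $f$ has compact support in $[t_1,t_2]\times\mathbb D^2\times(0,1)$. Let $n$ be the coordinate vector field along the cylinder. For a vector field $p$ and an antisymmetric tensor $S$ put
\[
 \Xi^{cab}\doteq\tfrac12\bigl(n^cS^{ab}+n^aS^{bc}+n^bS^{ac}\bigr),\qquad Y^{ab}\doteq n^ap^b+\nabla_c\Xi^{cab}.
\]
We have $\Xi^{cab}=-\Xi^{acb}$ and $\Xi^{cab}-\Xi^{cba}=n^cS^{ab}$. Thus $Y$ is symmetric and has divergence $f$ if
\[
 \nabla_c(n^cS^{ab})+n^ap^b-n^bp^a=0,\qquad\nabla_a(n^ap^b)+\tfrac12[\nabla_a,\nabla_c]\,\Xi^{cab}=f^b .
\]
The commutator term is algebraic in $S$. This is therefore a linear system of ordinary differential equations along $n$, and we solve it with $p$ and $S$ vanishing near the bottom of the cylinder. The solution depends smoothly on $s$, and its support in the variables of $\RR\times\mathbb D^2$ is contained in that of $f$. Finally we cut $Y$ off between the heights $2$ and $3$, which does not change it near $C$.
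\end{proof}

The last lemma is the standard solution of the linearized Einstein equation in the de Donder gauge, compare \cite{Hack}.

\begin{lemma}\label{le:linear}
Assume {\rm(H)}. Let $E$ be a smooth compactly supported symmetric tensor which is conserved on an open past set $\cP$ of $(\cM,g_0)$. There are smooth fields $(h,\psi)$, supported in $J_0^+(\supp E)$, such that on $\cP$ the derivative of $(\cE_0,P\varphi)$ at $(g_0,\varphi_0)$ in the direction $(h,\psi)$ equals $(E,0)$.
\end{lemma}

\begin{proof}
Up to constant factors, the classical equations are the Euler--Lagrange equations of the diffeomorphism invariant action with Lagrangian
\[
 \frac{F(\varphi)R-2\Lambda}{16\pi G}-\frac12\nabla^a\varphi\nabla_a\varphi-\frac12m^2\varphi^2,\qquad F(\varphi)\doteq1-8\pi G\xi\varphi^2 .
\]
Let $\mathcal L$ be the linearized Euler--Lagrange operator, and let $\mathcal KX$ be the Lie derivative of $(g_0,\varphi_0)$ along a vector field $X$. Invariance gives $\mathcal K^*\mathcal L=0$. The conservation of $E$ says that the source is annihilated by $\mathcal K^*$ on $\cP$. We show that $\mathcal L(h,\psi)=\mathcal J$ can be solved on $\cP$ for every compactly supported source $\mathcal J$ with this property.

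Since $F(\varphi_0)>0$, we can pass to the Einstein frame,
\[
 \bar g=Fg,\qquad\Bigl(\frac{\dif\bar\varphi}{\dif\varphi}\Bigr)^2=\frac1F+\frac3{16\pi G}\Bigl(\frac{F'}F\Bigr)^2 .
\]
In these variables the action is that of a minimally coupled scalar field with a smooth potential. The change of variables is pointwise and invertible, commutes with diffeomorphisms and preserves the causal structure. So we may assume minimal coupling, with a general potential.

Put $c_b\doteq\nabla^ah_{ab}-\frac12\nabla_bh^a{}_a$. Subtracting $\nabla_{(a}c_{b)}-\frac12g_{ab}\nabla^dc_d$ from the linearized Einstein tensor turns $\mathcal L$ into an operator which, up to constant factors, is normally hyperbolic in $\psi$ and the trace reverse of $h$. Let $(h,\psi)$ be its retarded solution with source $\mathcal J$. Applying $\mathcal K^*$ gives $\square c_b+R_b{}^ac_a=0$ on $\cP$. Since $c$ vanishes at early times, it vanishes on $\cP$. Hence $\mathcal L(h,\psi)=\mathcal J$ there.
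\end{proof}

\end{document}
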